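# Crumpling curved sheets: the Conti–Maggi exponent 5/3 for every Riemannian metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider thin elastic sheets of thickness $h$ with an arbitrary smooth reference metric. For every $\beta<5/3$, every short map of the midsurface into $\mathbb R^3$ is a uniform limit of deformations with energy $o(h^\beta)$ per unit thickness. This determines the Γ-limit for shells and non-Euclidean plates in the range $0<\beta<5/3$. Conti and Maggi proved this for flat sheets. For general metrics, the best known bound covered only $\beta<1$.

## 1. Introduction

Let $\Sigma$ be a smooth oriented surface. Let $S\Subset\Sigma$ be a connected open set with Lipschitz, possibly empty, boundary. Let $G$ be a smooth Riemannian metric near $\Sigma\times\{0\}$ in $\Sigma\times\mathbb R$, and let $g$ be the induced metric on $\Sigma$. The elastic energy of a deformation $y\in W^{1,2}$ is

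$$E_h(y)=\frac1h\int_{S\times(-h/2,h/2)}\operatorname{dist}^2\big(dy,SO(G)\big)\,d\mathrm{vol}_G .$$

Here $SO(G)$ is the set of orientation-preserving linear isometries from the tangent space to $\mathbb R^3$. This covers prestrained plates, where $\Sigma=\mathbb R^2$, and shells, where $G$ is the Euclidean metric near a surface in $\mathbb R^3$. The results also hold for any density comparable to $\operatorname{dist}^2$.

A Lipschitz map $u:S\to\mathbb R^3$ is *short* if $du\cdot du\le g$ almost everywhere. A $C^1$ map is *strictly short* if $du\cdot du<g$.

**Theorem 1.** Let $\beta<5/3$ and let $u_0:S\to\mathbb R^3$ be short. There are Lipschitz deformations $y_h$ such that, as $h\to0$,

$$\sup_{p,z}|y_h(p,z)-u_0(p)|\to0\qquad\text{and}\qquad h^{-\beta}E_h(y_h)\to0 .$$

**Theorem 2.** Let $0<\beta<5/3$, and identify $y$ with the map $y(p,hz)$ on $S\times(-\frac12,\frac12)$. Then $h^{-\beta}E_h$ Γ-converges in $L^2$ to the functional that equals $0$ on short maps independent of $z$, and $+\infty$ elsewhere. Sequences with $h^{-\beta}E_h$ bounded are precompact modulo translations.

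Nothing is assumed about the sign or the zero set of the Gauss curvature. Constant maps are short, so every sheet can be confined to any fixed ball with energy $o(h^\beta)$ for all $\beta<5/3$. In particular $\inf E_h=o(h^\beta)$ for every metric.

The mirror-buckled sphere, obtained by reflecting a cap in a plane, is also a short map. Pogorelov's classical ridge [Po] approximates it with energy of order $h^{3/2}$. By Theorem 1, that scaling is not optimal for $E_h$.

The energy $E_h$ does not penalize self-intersection. We make no claim for $5/3\le\beta<2$, where the Γ-limit is unknown even for flat sheets.

### Previous results

The case $\beta=0$ is membrane theory [LR]. At $\beta=2$ one obtains bending theories on $W^{2,2}$ isometric immersions [FJMM, LP].

For **flat** sheets, Conti and Maggi [CM] identified the Γ-limit for $0<\beta<5/3$ and proved the bound $Ch^{5/3}$ for confinement. Their construction smooths piecewise affine isometries, which do not exist for curved metrics. Related $h^{5/3}$ constructions treat indented cones [COT] and flat von Kármán plates [Vi].

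For **curved** metrics, the known general bounds come from convex integration. Jiménez-Bolaños and Lewicka [JL] treated shallow prestrain by taking Kirchhoff–Love extensions of mollified $C^{1,\alpha}$ solutions of the von Kármán constraint. For general metrics, Lewicka and Li [LL] obtained in this way $\inf E_h\le Ch^{4\alpha/(1+\alpha)}$ from $C^{1,\alpha}$ isometric immersions. The best available range, $\alpha<1/3$ [CHI], gives $\beta<1$, and [LL] describes $1\le\beta<2$ as uncharted.

Improving the Hölder exponent cannot give Theorem 1 by that route. The round sphere is rigid for $\alpha>2/3$ [CDS], which corresponds to $\beta=8/5$. See also the discussion in [Vi].

### Method

We keep the key idea of [JL]: absorb shallow curvature by a flexible solution of the von Kármán constraint, and then take a Kirchhoff–Love extension. Every metric is shallow on a small cell, so the idea can be applied recursively. We use polygonal solutions of the constraint instead of Hölder ones, and we never bend or subdivide an edge once it has been created.

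Sections 2 and 3 solve the discrete constraint. Lemma 1 is a stable counterpart of Brehm's extension theorem [Br], and the use of zigzags comes from Burago and Zalgaller [BZ]. Sections 4 and 5 iterate the construction on the curved surface. Section 6 smooths the resulting polyhedron. It uses the ridge of [Lo, Ve, CM] together with a new correction for curvature.

We write $a\asymp b$ if $cb\le a\le Cb$, and $J$ for rotation by $\pi/2$. We use the following consequence of Brouwer's theorem.

**(S)** Let $\Phi$ be a smooth map between Euclidean spaces, with $\Phi(z_0)=0$ and $d\Phi(z_0)$ onto. Given a neighbourhood of $z_0$, every continuous map that is uniformly close enough to $\Phi$ has a zero in it. This holds uniformly over compact families of pairs $(\Phi,z_0)$.

## 2. The discrete von Kármán constraint

Let $\mathbb E=\mathbb R^2\times\mathbb R^2\times\mathbb R$, with points $P=(X,U,v)$. Put

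$$q(P)=2X\cdot U+v^2,\qquad s(P,Q)=q(P-Q).$$

The form $q$ has signature $(3,2)$, and $\langle\cdot,\cdot\rangle$ denotes its bilinear form. An affine subspace is *null* if $s$ vanishes on it. The graph of an affine map $X\mapsto(U,v)$ is null exactly when $\operatorname{sym}\nabla U+\frac12\nabla v\otimes\nabla v=0$.

We need three facts.

* **(F1)** The function $s(\cdot,Q)$ is affine on null subspaces. Null subspaces have dimension at most two.
* **(F2)** If $X(P)=X(Q)$, then $s(P,Q)=(v(P)-v(Q))^2\ge0$.
* **(F3)** Let $l$ be a null line on which $X$ is not constant. The null planes through $l$ correspond to the null directions in the Lorentzian 3-space $l^\perp/l$, so there are infinitely many. One of them, the *vertical* plane, contains a direction $(0,U,0)$. The others are graphs over $X$. If $P,P'\notin l$ lie in two different such planes, then $s(P,P')\ne0$ by (F1). By (F2), two different graphs therefore have different *slopes* $\xi=\nabla_Xv$.

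A *frame* is a cyclic sequence $A_1,\dots,A_m\in\mathbb E$ such that the points $X(A_i)$ form a simple polygon, $s(A_i,A_{i+1})=0$, and $s(A_i,A_j)<0$ for distinct nonadjacent vertices. Angles equal to $\pi$ are allowed.

An *origami* of a frame is a triangulation of its polygon, with no new boundary vertices and with interior vertices lifted to $\mathbb E$, such that:

1. all edges are null, and adjacent triangles lie in different planes;
2. every triangle has an interior vertex;
3. the map from the lifted interior vertices to the values of $s$ on the interior edges has surjective differential.

**Lemma 1.** Let $\mathcal N$ be a finite set of null planes. Every frame with $m\ge4$ has an origami whose interior vertices avoid these planes.

*Proof.* Call $A_k$ a *contact* of $P$ if $s(P,A_k)=0$. We insert vertices one at a time. Before each insertion we add to $\mathcal N$ the planes of the triangles already made, the vertical planes of the current sides, and the planes $A_k+\{(0,U,0)\}$.

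*Step 1: insertion.* Suppose that $P$ avoids $\mathcal N$, lies over the closed polygon, has at least three contacts, and satisfies $s(P,A_k)\le0$ for all $k$. Let $A_j$ be a contact and let $Q=(1-r)P+rA_j$ with $0\le r<1$. We claim that $Q$ does not lie over the boundary of the polygon.

Suppose $X(Q)=X(Q')$, where $Q'$ is a vertex or an interior point of a side. Call that vertex, or the two ends of that side, the carriers of $Q'$. By (F1),

$$s(Q,A_k)=(1-r)s(P,A_k)+r\,s(A_j,A_k)\le0 .$$

By (F1) and (F2), the carriers are contacts of $Q$, and $v(Q)=v(Q')$.

If $r=0$, this puts $P$ in a plane of $\mathcal N$. Hence $X(P)$ is interior. If $r>0$, the carriers are contacts of both $P$ and $A_j$. Since $m\ge4$, we get $Q'\in(A_j,A_k]$ with $k=j\pm1$. Then $A_j$ and $A_k$ are contacts of $P$, and the three projections are collinear. So $P$ lies in the vertical plane of that side, a contradiction.

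The segments from $P$ to its contacts therefore cut the frame into frames. Adjacent triangles made by the same insertion are not coplanar, because $s(A_{i-1},A_{i+1})<0$. Triangles made by different insertions are not coplanar, by the choice of $\mathcal N$.

*Step 2: two moves.* Let $\Pi$ be a nonvertical null plane through $A_1A_2$. Let $K_\Pi$ be the set of points in its closed half-plane on the inner side of $A_1A_2$ that satisfy the affine inequalities $s(\cdot,A_k)\le0$ for $k\ge3$.

These inequalities are strict on the open segment $A_1A_2$. So $K_\Pi$ has nonempty interior, and they are strict there. By (F1) and (F2), this connected interior does not lie over any boundary point. Hence $K_\Pi$ is a compact convex polygon lying over the closed polygon of the frame.

A *flip* at $A_2$ inserts a point $P\ne A_2$ close to $A_2$ on the side $s(\cdot,A_3)=0$ of $K_\Pi$. Its contacts are exactly $A_1,A_2,A_3$. A flip makes two triangles and replaces $A_2$ by $P$ in the frame.

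A *cut* inserts a corner $P$ of $K_\Pi$, off the line $A_1A_2$, that has exactly four contacts. It makes four frames, each with fewer than $m$ vertices.

In both moves the vectors from $P$ to its contacts are linearly independent. Indeed, two of them span the direction of $\Pi$ and are orthogonal to it, while the others define independent linear functionals on it.

*Step 3: a cut is possible after two flips.* As $\Pi$ varies, the candidates for a flip fill segments on infinitely many null lines through $A_2$ in

$$H=A_2+\{A_1-A_2,\ A_3-A_2\}^\perp .$$

Since $\langle A_1-A_2,A_3-A_2\rangle>0$, the 3-space $H$ is nondegenerate and does not contain $A_1$. Any three of the lines span $H$. So a flip can avoid any finite family of affine subspaces that do not contain $H$.

First flip at $A_1$, avoiding $\mathcal N$ and the affine hulls of all triples from $A_3,\dots,A_m$. Then flip at $A_2$, avoiding $\mathcal N$ and the affine hull of the new $A_1$ with each such triple. Now $A_1,A_2,A_i,A_j,A_k$ are affinely independent whenever $A_i,A_j,A_k$ are, for $3\le i<j<k$.

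Three collinear vertices are never all contacts of one point, because their line is not null. The points having five given affinely independent contacts lie on a line, because $s(\cdot,A)-s(\cdot,A')$ is affine. If two of them are corners off $A_1A_2$ for different planes $\Pi$, that line is not null by (F3). It then contains at most two such points.

So for all but finitely many $\Pi$, each corner off $A_1A_2$ has exactly four contacts. By (F3), each plane of $\mathcal N$ contains such corners for at most one $\Pi$. A cut is therefore possible.

Induction on $m$ gives a triangulation with properties 1 and 2. Group the interior edges by their later endpoint. The differential in property 3 is then block triangular, and its diagonal blocks are surjective by Step 2. ∎

## 3. Subdividing a frame

Data $(X_i,s_{ij})_{i,j\le m}$ have *quality* $\Theta$ if:

* $4\le m\le\Theta$ and $|X_i|\le\Theta$;
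* the $X_i$ form a simple polygon, and each vertex is at distance at least $1/\Theta$ from each side of which it is not an endpoint;
* $s_{ij}=0$ for adjacent vertices, and $-\Theta\le s_{ij}\le-1/\Theta$ for all other pairs.

Given a field $D$ of quadratic forms on a convex set, put

$$\rho(X,X')^2=\int_0^1D_{X+r(X'-X)}(X'-X)\,dr .$$

To put *teeth of size $d$* on a segment of $D$-length $\ell$, divide it into $\lceil \ell/2d\rceil$ arcs of equal $D$-length. The ends of the arcs are *valleys*, and have height $0$. In each arc choose a *peak* at equal $\rho$-distance from both ends. Its height is that distance.

**Lemma 2.** Let a triangle have diameter at most $C_0$ and area at least $1/C_0$. Suppose $C_0^{-1}\le D\le C_0$ and $\operatorname{Lip}D\le C_0$. Put teeth of size $d\le d(C_0)$ on its sides. For marked points $X,X'$ with heights $v,v'$, the quantity $(v-v')^2-\rho(X,X')^2$ vanishes if the points are consecutive. Otherwise it is at most $-c(C_0)d^2$.

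*Proof.* Consecutive distances and peak heights are $d(1+O(d))$. So only nonconsecutive pairs with $\rho\le3d/2$ need checking. These are the $i$-th and $j$-th points from a corner on two different sides, with $1\le i,j\le C$. Let $\theta\ge c$ be the $D$-angle at that corner. Then

$$\rho^2=d^2\big(i^2+j^2-2ij\cos\theta+O(d)\big),\qquad (v-v')^2\le d^2\big((i-j)^2+O(d)\big).$$

Subtracting gives the claim. ∎

In the next lemma it is essential that the constants do not depend on $n$.

**Lemma 3.** There is an absolute constant $\Theta_0$ with the following property. For each compact family of frames with $m\ge4$ there are $\tau_0\in(0,1)$ and $C_1$ such that, for all even $n\ge4$ and $0<\tau\le\tau_0$, each frame of the family has an edge-to-edge subdivision into frames $Q$ satisfying:

1. The old vertices and sides are unchanged, and all vertices satisfy $|P|\le C_1$. Each new edge has exactly one end at a new vertex called a peak. Each peak has degree two.
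2. In suitable coordinates $X=X_Q+T_QZ$, centred at a vertex of $Q$, the data $\big(Z_i,\ n^2\tau^{-1}s(P_i,P_j)\big)$ of $Q$ have quality $\Theta_0$.
3. $C_1^{-1}n^{-2}\le\det T_Q\le C_1n^{-1}$ and $\sum_Q\|T_Q\|^2\le C_1\log n$.

*Proof.* By compactness it suffices to treat frames near a given one.

*Step 1: creating slack.* Take an origami of the given frame. Call its triangles *faces* and its interior edges *folds*. By the implicit function theorem, for nearby frames and small $\tau$ we can move the interior vertices so that $s=-\tau$ on every fold. Let $F(X)\in\mathbb E$ be the piecewise affine lift.

On a face $\Delta$ with slope $\xi_\Delta$, the vector $N_\Delta=(0,-\xi_\Delta,1)$ satisfies $q(N_\Delta)=1$. It is orthogonal to the face and to every $(0,U,0)$.

Identify each face affinely, preserving orientation, with the triangle $\{y\ge0,\ |x|\le1-y\}$. If the face has a boundary side, place that side at $y=0$ and call the face a boundary face. On each face, $s(F(X),F(X'))=-\tau D^0(X-X')$. Here $D^0=dy^2$ on boundary faces, and $D^0=\frac14dx^2+\frac34dy^2$ on the others.

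On boundary faces define the covector field

$$V_\Delta=-\tfrac14\big(xy^2\,dx+y(1-y-x^2)\,dy\big).$$

On the others put $V_\Delta=0$. The field vanishes at the vertices and on $y=0$, and it has zero tangential component on every side.

Along a fold, $V_\Delta-V_{\Delta'}$ and $\xi_\Delta-\xi_{\Delta'}\ne0$ both annihilate the tangent. Hence $V_\Delta-V_{\Delta'}=\zeta\,(\xi_\Delta-\xi_{\Delta'})$ for a polynomial $\zeta$ that vanishes at both ends. Put $\zeta=0$ on the boundary sides, and extend $\zeta$ polynomially over each face. Then

$$\tilde F=F+\tau\big((0,V_\Delta,0)+\zeta N_\Delta\big)$$

is continuous and equals $F$ on the boundary. Within a face,

$$s\big(\tilde F(X),\tilde F(X')\big)=-\tau\rho(X,X')^2+\tau^2\big(\zeta(X)-\zeta(X')\big)^2. \tag{1}$$

Here $\rho$ is associated with $D=D^0-2\operatorname{sym}\nabla V_\Delta$. On boundary faces

$$D=\tfrac12y^2dx^2+\tfrac12(3-2y-x^2)\,dy^2,\qquad 3-2y-x^2\ge1 .$$

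*Step 2: the mesh.* Divide each nonboundary face regularly into $n^2$ triangles, and normalize them by $n^{-1}I$.

On a boundary face, divide the segment $y=j/n$ into $\min(j,n-j)$ equal intervals, for $1\le j\le n$. The last segment is a single point. The numbers of intervals on consecutive segments differ by one. Triangulate the strip between them by joining the $i$-th point of the segment with fewer points to the points $i$ and $i+1$ of the other.

The strip above $y=j/n$ has at most $2j+1$ triangles. Normalize them by $\operatorname{diag}(1/j,1/n)$. Keep the strip $0\le y\le1/n$ as a single trapezoid, normalized by $\operatorname{diag}(1,1/n)$. Composing with the identifications of the faces defines $T_Q$ and gives property 3.

Each fold is divided into $n$ equal parts from both sides. In normalized coordinates, each triangle with the field $n^2D$ satisfies the hypotheses of Lemma 2 with an absolute $C_0$. Also, $V_\Delta$ and $\zeta$ oscillate by $O(1/n)$ on every piece, because their $x$-derivatives are $O(y)$ on boundary faces.

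*Step 3: lifting.* On each interior mesh edge that is not in a fold, put teeth for $n^2D$ of a small absolute size $d$. On each mesh edge in a fold, put a single peak of height $1/2$ at the midpoint. Mesh vertices are valleys. Lift a marked point $X$ of height $v$ to

$$P=\tilde F(X)+\frac{\sqrt\tau}{n}\,vN+\frac{B_0\tau}{n}\,W .$$

The absolute constant $B_0$ is chosen below. Except at peaks on folds, take $N=N_\Delta$ and $W=0$.

At a peak on a fold, choose $N$ with $q(N)=1$ orthogonal to both adjacent faces of $F$. To see that this is possible, let $\Pi,\Pi'$ be their direction planes at $\tau=0$. On $\Pi^\perp$ the form $q$ is nonnegative of rank one, with kernel $\Pi$. The plane $\Pi^\perp\cap\Pi'^\perp$ differs from $\Pi$, so it contains a vector with $q=1$. This choice extends continuously to nearby frames and small $\tau$.

Two vectors of $\Pi^\perp$ with $q=1$ have product $\pm1$. So we may assume $|\langle N,N'\rangle|\le2$ for all the vectors used on one face.

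To define $W$ at such a peak, consider each of the two adjacent pieces. Let $\lambda$ be the affine function on the piece that vanishes on the fold and has maximum $1$. Choose $W$ such that, on both pieces,

$$\langle W,F(X')-F(X)\rangle=\lambda(X')/n .$$

The two conditions agree along the fold. The two face planes are uniformly distinct and $|\nabla\lambda|\le Cn$, so we can take $|W|\le C$. For all other marked points put $\lambda=0$.

Take two marked points of one piece. By (1) and the oscillation bound,

$$\frac{n^2}{\tau}s(P,P')=-n^2\rho(X,X')^2+q(vN-v'N')-2B_0\big(\lambda(X')+\lambda'(X)\big)+O(\sqrt\tau), \tag{2}$$

uniformly in $n$. The main term vanishes for consecutive points.

Consider a nonconsecutive pair with no peak on a fold. Lemma 2 shows that the main term is at most $-c$. The same holds on the trapezoid: two such points of its top side have $n\rho\ge3d/2$, and a base vertex and a top point have $n^2\rho^2\ge1/2$.

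For every other nonconsecutive pair, $\lambda(X')+\lambda'(X)\ge c$. The first two terms in (2) are bounded by an absolute constant, so a large absolute $B_0$ makes the main term at most $-1$. Thus the marked points and the main terms have absolute quality. In normalized coordinates, the lifting moves the projections by $O(\sqrt\tau)$.

*Step 4: making the edges exactly null.* Let a peak $P$ have neighbours $P_1,P_2$. Replace it by $P+\mu_1(P_1-P)+\mu_2(P_2-P)$. In units of $\tau/n^2$, the values of $s$ on its two edges become

$$(1-\mu_1)\mu_2\,s_{12}+O(\sqrt\tau),\qquad (1-\mu_2)\mu_1\,s_{12}+O(\sqrt\tau),$$

where $s_{12}=n^2\tau^{-1}s(P_1,P_2)\le-c$. Both vanish for some $\mu_1,\mu_2=O(\sqrt\tau)$.

The values of $s$ between affine combinations are determined by the pairwise values. So all normalized data change by $O(\sqrt\tau)$. For small $\tau_0$ this gives property 2. The pieces remain simple and keep their orientations, and the outer boundary is fixed. By winding numbers, they still tile the polygon. ∎

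## 4. Cells on a curved surface

Let $(M,g)$ be a compact oriented surface. All constructions take place at a fixed positive distance from $\partial M$. We identify tangent planes with $\mathbb R^2$ by oriented orthonormal bases.

A *cell* consists of:

* a chart $\pi(X)=\exp_o(TX)$, where $T$ is linear and $\det T>0$;
* a geodesic polygon with vertices $p_i=\pi(X_i)$;
* image points $u_i\in\mathbb R^3$ and a number $\delta>0$.

It has quality $\Theta$ if the data $X_i$ and

$$s_{ij}=\delta^{-2}\big(|u_i-u_j|^2-d_g(p_i,p_j)^2\big)$$

have quality $\Theta$. In particular, each side has the same length as its image segment.

Let $L\ge w$ be the singular values of $T$, and put

$$t=\frac{\delta}{Lw},\qquad \kappa=\frac1t+tL .$$

For fixed $\Theta$, the diameter of a small cell is comparable to $L$. Define the von Kármán ansatz and its exact defect by

$$\mathcal U(X,U,v)=\big(TX+\delta^2T^{-\top}U,\ \delta v\big),$$

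$$\tilde s(P,P')=\delta^{-2}\big(|\mathcal U(P)-\mathcal U(P')|^2-d_g(\pi X,\pi X')^2\big).$$

**Lemma 4.** Fix $\Theta$ and a bounded set of points $P$. For cells of quality $\Theta$ with small $\kappa$, the following hold, whatever the ratio $w/L$.

1. In the chart $\pi$, geodesic segments parametrized by $[0,1]$ are $O(L^2)$-close in $C^2$ to affine segments.
2. $\tilde s=s+O(\kappa^2)$.
3. After an orientation-preserving rigid motion of $\mathbb R^3$, we have $u_i=\mathcal U(A_i)$, with $X(A_i)=X_i$ and $|A_i|\le C(\Theta)$.

*Proof.* By Gauss's lemma, in normal coordinates $g=|dz|^2+k(z)(z\wedge dz)^2$ with $k$ smooth. Therefore

$$\pi^*g=|T\,dX|^2+(Lw)^2k(TX)(X\wedge dX)^2 .$$

The inverse of this metric is $O(w^{-2})$, so its Christoffel symbols are $O(L^2)$. This proves part 1.

Evaluating the energy of curves on the geodesic and on the affine segment gives $d_g^2=|T(X-X')|^2+O(L^2w^2)$. Put $H=\delta^2(T^\top T)^{-1}$, so that $\|H\|=t^2L^2$. Then

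$$|\mathcal U(P)|^2=|TX|^2+\delta^2\big(q(P)+U\cdot HU\big).$$

Since $\mathcal U$ is linear, part 2 follows.

For part 3, choose three vertices whose $X$-triangle has area at least $c(\Theta)$. Measure $X_i$ and $u_i$ from one of them, and rotate the coordinates so that $T=\operatorname{diag}(L,w)$. Polarization gives

$$u_i\cdot u_j=TX_i\cdot TX_j+O(\delta^2). \tag{3}$$

The linear map $F:\mathbb R^2\to\mathbb R^3$ that interpolates the three chosen vertices satisfies $F^\top F=T^\top T+O(\delta^2)$. Rotate $\mathbb R^3$ so that $F$ maps into $\mathbb R^2$ and is upper triangular with positive diagonal. Then

$$F_{11}=L+O(\delta^2/L),\quad F_{12}=O(\delta^2/L),\quad F_{22}=w+O(\delta^2/w).$$

That is, $F=T+\delta^2T^{-\top}O(1)$.

By (3), the horizontal part of any $u_i$ is $FX_i+F^{-\top}O(\delta^2)=TX_i+\delta^2T^{-\top}O(1)$. Its squared length is $|TX_i|^2+O(\delta^2)$. By (3) again, the vertical part is $O(\delta)$. A translation restores the original origin. ∎

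Call the vertical direction in part 3 the *normal of the cell*. It is the oriented normal of the image of the three chosen vertices.

Consider a triangle with bounded vertices in $\mathbb E$, with $X$-area bounded below and with slope $\xi$. The horizontal part of $\mathcal U$ is $T(X+HU)$. So the image triangle is a graph with gradient $\delta T^{-\top}\tilde\xi$, where $\tilde\xi=\xi+O(\kappa^2)$. Hence

$$\text{its oriented normal is within }CtL\text{ of the normal of the cell.} \tag{4}$$

Suppose two such triangles share a side on which $\tilde s=0$, of length $\ell$, and that their slopes differ by at least a fixed constant. Let $TE$ be the horizontal part of the image of that side. Then $\tilde\xi-\tilde\xi'=\lambda JE$ with $|\lambda|\asymp1$, and $\delta T^{-\top}JE=tJTE$. Hence

$$\text{the angle between their oriented normals is }\asymp t\ell. \tag{5}$$

Fix $\Theta\ge2\Theta_0$. Let $\mathcal K$ be the compact family of frames of quality $\Theta$ with $|A_i|\le C(\Theta)$. By Lemma 4 and compactness, the tuple $(A_i)$ of a cell is within $o(1)$ of $\mathcal K$ as $\kappa\to0$. Let $\tau_0$ and $C_1$ be given by Lemma 3 for $\mathcal K$, and enlarge $C_1$ by a fixed factor.

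**Lemma 5.** Fix an even $n\ge4$ and $\tau_1\in(0,\tau_0]$. There are $\kappa_0,c,C>0$ such that the following holds for $\tau\in[\tau_1,\tau_0]$. Every cell of quality $\Theta$ with $\kappa\le\kappa_0$ has an edge-to-edge subdivision into cells of quality $\Theta$, with its vertices, sides and image points unchanged. The children satisfy

$$\delta'=\frac{\delta\sqrt\tau}{n},\qquad \frac1{C_1n^2}\le\frac{L'w'}{Lw}\le\frac{C_1}{n},\qquad \sum L'^2\le C_1L^2\log n. \tag{6}$$

Moreover $w'\ge cw$, every new edge has length at least $cL$, and each child's normal is within $CtL$ of the parent's.

*Proof.* Apply Lemma 3 to a frame in $\mathcal K$ nearest to $(A_i)$. Then replace the old vertices by the $A_i$.

Choose a unit covector $x$ with $|TX|\ge L|x(X)|$ for all $X$, and a small $\omega>0$. Move the $X$-coordinate of each peak by at most $4\omega$, so that its value of $x$ differs from those of both neighbours by at least $\omega$. This gives the lower bound on lengths.

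For each peak $P$, with neighbours $P_1,P_2$, we now solve $\tilde s(P,P_1)=\tilde s(P,P_2)=0$ for the coordinates $(U,v)$ of $P$. At the configuration of Lemma 3, the corresponding equations for $s$ have independent gradients in $(U,v)$.

Indeed, otherwise $P-P_2=\lambda(P-P_1)+(0,U,0)$ with $\lambda\neq0$. Nullity of both edges then gives $\langle P-P_1,P-P_2\rangle=0$. This contradicts $s(P_1,P_2)<0$.

By (S) and Lemma 4, there is a solution arbitrarily close to that configuration if $\omega$ and $\kappa_0$ are small. This is uniform, because $n$ and $\tau_1$ are fixed.

Join the vertices by geodesics. By Lemma 4(1), this subdivides the cell. Give the piece $Q$ the centre $\pi(X_Q)$ and the linear map $T'=d\pi_{X_Q}T_Q$. By Lemma 4(1), its vertices have coordinates $T_Q^{-1}(X-X_Q)+o(1)$. Its data are therefore arbitrarily close to data of quality $\Theta_0$, and its side lengths are exact. So it has quality $\Theta$.

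The differential of $\exp_o$ is $o(1)$-close to an isometry. The remaining claims thus follow from Lemma 3 and (4). ∎

## 5. Polyhedral approximation

For a small geodesic triangle $\Delta$, let $L_\Delta$ be its longest side. Let $w_\Delta$ be the smallest altitude of the Euclidean triangle with the same side lengths.

**Proposition 6.** Let $u_0:M\to\mathbb R^3$ be smooth and strictly short, and let $M_0\subset\operatorname{int}M$ be compact. Fix $\varepsilon\in(0,\frac1{10})$ and $\alpha_0,r_0>0$, and put $\Lambda=h^{-\varepsilon}$. For all small $h$ there are a geodesic triangulation of a region containing $M_0$ and a map $u$ from its vertices to $\mathbb R^3$ that preserves all edge lengths, such that:

1. $|u-u_0|\le r_0$ at the vertices.
2. $L_\Delta\le C\Lambda^{-2}$ and $w_\Delta\asymp(hL_\Delta)^{1/3}$. Triangles that share an edge have comparable $L_\Delta$.
3. $\sum_\Delta L_\Delta^2\le C\Lambda$.
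4. Across an interior edge of length $\ell$, the angle $\alpha$ between the oriented normals of the image triangles satisfies $c\Lambda\ell\le\alpha\le\min(C\Lambda^2\ell,\alpha_0)$.

The constants do not depend on $h$.

*Proof. Step 1: a nearly isometric immersion.* The Nash–Kuiper theorem [Na, Ku] says that a strictly short $C^1$ immersion of a compact Riemannian surface in $\mathbb R^3$ is a uniform limit of $C^1$ isometric immersions.

Since $M$ immerses in $\mathbb R^3$, it has a $C^1$ isometric immersion $f_1$. The map $(f_1+u_0)/2$ is a strictly short immersion, because $|du_0(a)|<|df_1(a)|$ for $a\ne0$. Applying the theorem and repeating, we may assume $|f_1-u_0|<r_0/4$.

For small $\eta,\theta_0>0$, smoothing $\sqrt{1-\eta^2}\,f_1$ gives a smooth immersion $f$ with

$$|f-u_0|<r_0/2,\qquad |df\cdot df-(1-\eta^2)g|\le\theta_0\eta^2 .$$

*Step 2: the initial cells.* Put $L_0=\Lambda^{-2}$. Subdivide a fixed smooth triangulation of $M$ regularly at scale $L_0$. Keep the triangles near $M_0$ and replace their edges by geodesics. These triangles are uniformly nondegenerate.

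Put teeth of a fixed small size on the edges, for the metric $L_0^{-2}g$. Map the valleys by $f$. Map the peak between valleys $p,p'$ to the apex of the isosceles triangle with base $[f(p),f(p')]$ and legs $d_g(p,p')/2$, pointing towards the oriented normal $\nu_f(p)$. A marked point $p_i$ of height $v_i$ then has image

$$u_i=f(p_i)+\eta L_0\big(v_i+O(\theta_0)\big)\nu_f+o(L_0)\qquad(h\to0).$$

On each triangle take $T=L_0I$, centred at a corner, and $\delta=\eta L_0$. Then

$$s_{ij}=(v_i-v_j)^2-|X_i-X_j|^2+O(\theta_0)+o(1),$$

and $s_{ij}=0$ exactly for adjacent vertices. Fix $\theta_0$ small. By Lemma 2, for small $h$ these cells have a quality $\Theta\ge2\Theta_0$ that does not depend on $\eta$ or $f$. They have $t=t_0:=\eta\Lambda^2$, and the normals of adjacent cells differ by $O(\eta)$.

*Step 3: iteration.* The number $\Theta$ determines $\tau_0$ and $C_1$. Fix an even $n$ so large that

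$$2\le\max\big(C_1/\sqrt{\tau_0},\ C_1\log n\big)\le(n/C_1)^\varepsilon. \tag{7}$$

Put $\tau_1=\tau_0(C_1^2n)^{-2}$ and $t_k=(\sqrt{\tau_0}/C_1)^kt_0$. We choose $\eta$ small after $n$, and $h$ small after $\eta$ and $f$.

Subdivide a cell by Lemma 5 whenever $w>(hL)^{1/3}$. Otherwise call it *final*. Initial cells are not final. For a cell of generation $k$, use $\tau=\tau_0(t_k/t)^2$. By (6) and induction, the cells of generation $k$ satisfy

$$t_k\le t\le C_1^2n\,t_k,\qquad Lw\le(C_1/n)^k .$$

In particular $\tau\in[\tau_1,\tau_0]$.

A cell that is subdivided has $Lw\ge w^2>h$. So the process stops, and every generation satisfies $(n/C_1)^{k-1}\le1/h$. By (6) and (7),

$$t\ge c\eta\Lambda\ \text{ for every cell},\qquad \sum_{\text{all cells}}L^2\le C\Lambda. \tag{8}$$

Every cell lies in an initial cell, so $L\le C(\Theta)L_0$ and $tL\le Cn\eta$. Hence $\kappa$ is as small as we wish at every step. This justifies each use of Lemma 5.

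The parent of a final cell is not final, so final cells have $w\asymp(hL)^{1/3}$.

Let $e$ be a side of a final cell, of length $\ell$. Either $e$ is initial, or it was created inside a cell with $L\asymp\ell$. All later cells having $e$ as a side lie within that cell. In both cases, therefore, every cell having $e$ as a side has $L\asymp\ell$.

Sum the changes of normal along the two chains of cells on either side of $e$. The normals of the two final cells at $e$ differ by at most

$$C\sum_kt_k\,\ell\le Ct_0\ell. \tag{9}$$

Here $C$ does not depend on $\eta$.

*Step 4: triangulating the final cells.* For a frame in $\mathcal K$ with $m$ sides, apply Lemma 1 $m+1$ times. Each time, forbid all the planes used before. This gives $m+1$ origamis whose triangles on any given boundary side have pairwise different slopes.

By (S), these origamis persist for nearby boundary vertices and with $s$ replaced by $\tilde s$. Cover $\mathcal K$ by finitely many such neighbourhoods. If $\kappa$ is small, each final cell then has $m+1$ geodesic triangulations with exact edge lengths. They have boundedly many triangles, uniformly nondegenerate in the coordinates $X$. Thus $L_\Delta\asymp L$ and $w_\Delta\asymp w$. By (5), their interior folds have $\alpha\asymp t\ell$.

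Choose the triangulations one cell at a time. Consider a side whose other cell has already been triangulated. By (5), at most one of the $m+1$ options makes the angle there smaller than $ct\ell$. So some option is good on all sides.

By (4), (5), (8) and (9), all interior edges satisfy $c\Lambda\ell\le\alpha\le Ct_0\ell\le C\eta$. Taking $\eta$ small gives property 4. Properties 2 and 3 follow from Step 3.

Finally, the image of a new vertex is within $CL_0$ of the images of its parent's vertices. There are $O(\log(1/h))$ generations, which gives property 1. ∎

## 6. Smoothing the polyhedron

The triangles may be very thin. We need to flatten them with strain $O(w^2)$, rather than $O(L^2)$. This is possible if their sides are allowed to curve slightly.

**Lemma 7.** Let $\Delta$ be a small nondegenerate geodesic triangle, with $L=L_\Delta$ and $w=w_\Delta$. There is a smooth map $\phi:\Delta\to\mathbb R^2$ that sends its vertices to those of the equally oriented Euclidean triangle with the same side lengths, and satisfies

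$$\operatorname{dist}(d\phi,SO(g))\le Cw^2,\qquad |\nabla^2\phi|\le Cw .$$

The area of $\Delta$ is comparable to $Lw$. The angles at the ends of a side of length $\ell$ are at least $cw/\ell$.

*Proof.* Use Fermi coordinates $z=(x,y)$ along the longest side. The metric is Euclidean up to $O(y^2)$, and the Christoffel symbols are $O(|y|)$. The vertices are $z_1=0$, $z_2=(L,0)$ and $z_3=(x_3,y_3)$ with $y_3>0$.

Along unit-speed geodesics $y''=O(|y|)$, so $\Delta$ lies in $|y|\le2y_3$. The other two sides therefore have lengths $\ell_i=|z_3-z_i|(1+O(y_3^2))$.

Write the Euclidean apex as $z_3+a$. The numbers $c_i=a\cdot(z_3-z_i)$ must satisfy $2c_i=O(y_3^2\ell_i^2)-|a|^2$. Inverting the linear map $a\mapsto(c_1,c_2)$ gives

$$|a|\le C\,\frac{|c_1|\ell_2+|c_2|\ell_1}{Ly_3}.$$

By the contraction principle there is a solution with $|a|\le Cy_3\ell_1\ell_2$. Thus $w\asymp y_3$ and $|c_i|\le Cw^2\ell_i^2$. In the chart the sides have curvature $O(w)$, which gives the claims about area and angles.

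Let $\xi$ be the linear function with $\xi(x,0)=x$ that is constant along the bisector at $z_3$ of the straight triangle $z_1z_2z_3$. The angle at $z_3$ is at least $\pi/3-o(1)$, so $|\nabla\xi|\le C$. By the angle bisector theorem, $\xi_3=\xi(z_3)\asymp\ell_1$ and $L-\xi_3\asymp\ell_2$.

Fix $\chi\in C_c^\infty(0,1)$ with $\int r\chi(r)\,dr=1$. Define $B$ by $B(0)=B(L)=0$ and

$$B''(\xi)=-\frac{c_1}{y_3\xi_3^2}\,\chi\Big(\frac{\xi}{\xi_3}\Big)-\frac{c_2}{y_3(L-\xi_3)^2}\,\chi\Big(\frac{L-\xi}{L-\xi_3}\Big).$$

Then $|B'|\le CwL$, $|B''|\le Cw$ and $|B'''|\le C$. Put

$$\phi(z)=z+V(z),\qquad V(z)=B(\xi)e_2+B'(\xi)J(z-\xi e_1).$$

We have $V(z_1)=V(z_2)=0$, and

$$V(z_3)\cdot(z_3-z_1)=y_3\big(B-\xi_3B'\big)(\xi_3)=c_1,$$

$$V(z_3)\cdot(z_3-z_2)=y_3\big(B+(L-\xi_3)B'\big)(\xi_3)=c_2 .$$

Hence $V(z_3)=a$. Finally, $\nabla V=B'J+B''J(z-\xi e_1)\otimes\nabla\xi$, and $|z-\xi e_1|\le Cw$ on $\Delta$. Both estimates follow. ∎

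**Proposition 8.** Let $u_0,M_0,\varepsilon,r_0$ be as in Proposition 6. For small $h$ there are Lipschitz maps $u,\nu$ from a neighbourhood of $M_0$ to $\mathbb R^3$, with $|u-u_0|\le2r_0$ and $|du|+|\nu|\le C$, such that

$$\int_{M_0}\operatorname{dist}^2\big((du,\nu),SO(3)\big)+h^2|d\nu|^2\le Ch^{5/3-9\varepsilon}.$$

Here $du$ is written in an oriented orthonormal frame.

*Proof.* Apply Proposition 6 to a slightly larger compact set, with a small absolute $\alpha_0$. On each triangle, let $u$ be the map $\phi$ of Lemma 7, placed in the plane of the image triangle. Let $\nu$ be the oriented normal of that plane. These maps do not match across edges, and we now join them.

*Step 1: coordinates at an edge.* Let $e$ be an interior edge, with length $\ell$ and angle $\alpha$. The two adjacent triangles have comparable widths. Let $w$ be the smaller one. In oriented Fermi coordinates $(x,y)$ along $e$, put

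$$r(x)=x(\ell-x)/\ell,\qquad \omega=c_0w/\ell,\qquad \sigma(x)=\omega\, r(x).$$

Take $c_0$ small. By the angle bound in Lemma 7, the zones $|y|\le6\sigma(x)$ lie in the adjacent triangles, and zones of different edges meet only at vertices. We work where $r\ge h^3$. Step 5 treats the rest.

Write $\mathbb R^3=\mathbb R\times\mathbb R^2$. Place the image edge on $[0,\ell]\times\{0\}$ and the image triangles in the directions $(\pm\cos\theta,\sin\theta)$, where $|\theta|=\alpha/2$.

We describe the side $y\ge0$, and put $\mathbf e=(\cos\theta,\sin\theta)$. The other side is treated in the same way after reflecting the domain and the target. Write

$$\phi(x,0)=\big(x+a(x),\ b(x)\mathbf e\big).$$

Both $a$ and $b$ vanish at $0$ and $\ell$. Lemma 7 gives

$$|b''|\le Cw,\qquad |b'|+|b|/r\le Cw\ell,\qquad |a'|+|a|/r\le Cw^2. \tag{10}$$

It also gives $\partial_y\phi(x,0)=(-b',\mathbf e)+O(w^2)$. So in the zone,

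$$\phi=\big(x+a-yb',\ (y+b)\mathbf e\big)+R,\qquad |\nabla R|+|R|/\sigma\le Cw^2. \tag{11}$$

*Step 2: the cross-section.* We round the corner and then add a bump. The size of the bump will absorb $b$, and its position will absorb $a$.

Fix a smooth nondecreasing $\varphi$ that equals $0$ near $0$ and $1$ on $[1,\infty)$. Fix a nonzero odd $\psi\in C_c^\infty(-1,1)$. Define constants $k$ and $\gamma_0$ by

$$(0,\gamma_0)+\int_0^1\big(\cos(\theta\varphi),\sin(\theta\varphi)\big)=(1+k)\mathbf e .$$

Then $k\asymp\alpha^2$ and $|\gamma_0|\le C\alpha$. Define the following functions of $x$:

$$b_0=k\sigma,\qquad m=b_0-b,\qquad \bar b=\tfrac12(b_0+b),\qquad \tilde a=a+\tfrac12bb',$$

$$\zeta=m\Big(\frac3k+\int_{\ell/2}^x\frac{\tilde a}{m^2}\Big),\qquad y_0=\zeta-\tfrac12\bar b .$$

Write $[f]=|f|+r|f'|+r^2|f''|$. Since $k\ge c\Lambda^2\ell^2$, (10) gives

$$\Big[\frac{m}{k\sigma}-1\Big]\le C\Lambda^{-2},\qquad \Big[k\int_{\ell/2}^x\frac{\tilde a}{m^2}\Big]\le C\Lambda^{-2}\log\frac1h .$$

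Both bounds tend to zero. Hence $m>0$ and $[y_0/\sigma-3]\le\frac12$.

Define a small $\mu(x)>0$ by $\sigma\int(1-\cos(\mu\psi))=m$. The square root of this integral extends to a smooth odd function of $\mu$ with nonzero derivative at $0$. Therefore $[\mu]\le C\alpha$. Set

$$\vartheta=\theta\,\varphi\Big(\frac y\sigma\Big)+\mu\,\psi\Big(\frac{y-y_0}{\sigma}\Big),\qquad \gamma=(0,\gamma_0\sigma)+\int_0^y(\cos\vartheta,\sin\vartheta)\,dy' .$$

Then $|\gamma_y|=1$. For $\sigma\le y\le y_0-\sigma$ we have $\gamma=(y+b_0)\mathbf e$. Since $\psi$ is odd, $\gamma=(y+b)\mathbf e$ for $y\ge y_0+\sigma$.

Put $a_0=-\frac12b_0b_0'$. Define $\Psi$ by $\Psi_y=-\gamma_x\cdot\gamma_y$, with $\Psi=a_0-yb_0'$ for $\sigma\le y\le y_0-\sigma$. The new maps are

$$u=(x+\Psi,\ \gamma),\qquad \nu=(-\gamma_x\cdot J\gamma_y,\ J\gamma_y). \tag{12}$$

*Step 3: matching.* For $y\le\sigma$, the maps (12) depend only on $\theta$ and $\sigma$. Their values at $y=0$ are fixed by the reflection. So the two sides agree along $e$.

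Beyond the bump, $\Psi=a_1-yb'$ for some function $a_1(x)$. We show that $a_1=a$.

On the bump, write $\gamma=(y_0+\bar b)\mathbf e+\tilde\gamma(x,Y)$ with $Y=y-y_0$. The component of $\tilde\gamma$ along $\mathbf e$ is odd in $Y$, and the other component is even. So $\tilde\gamma_x\cdot\tilde\gamma_Y$ is odd, and

$$\int_{y_0-\sigma}^{y_0+\sigma}\gamma_x\cdot\gamma_y\,dy=(y_0+\bar b)'(2\sigma-m)-2\sigma y_0' .$$

Comparing the values of $\Psi$ at the two ends gives

$$a_1-a_0=(y_0+\bar b)'m-y_0m'=\zeta'm-\zeta m'+\tfrac12(\bar bm)'=\tilde a+\tfrac12(b_0b_0'-bb').$$

Thus $a_1=a$.

For $y\ge5\sigma$, then, $u$ is the main term of (11) and $\nu$ is the normal of the triangle. On $5\sigma\le y\le6\sigma$ we add $R$ times a cutoff in $y/\sigma$. This joins $u$ to $\phi$ and changes $du$ by $O(w^2)$.

*Step 4: estimates.* For $i+j\le2$ we have $|\partial_x^i\partial_y^j\vartheta|\le C\alpha r^{-i}\sigma^{-j}$. Consequently

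$$|\partial_x^i\partial_y^j(\gamma_1-y)|\le C\alpha^2r^{-i}\sigma^{1-j},\qquad |\partial_x^i\partial_y^j\gamma_2|\le C\alpha\, r^{-i}\sigma^{1-j}.$$

It follows that $|\gamma_x|\le C\alpha\omega$, $|\Psi_{xy}|\le C\alpha^2\omega/r$ and $|d\nu|\le C\alpha/\sigma$. Integrating from $y=\sigma$ gives $|\Psi_x|\le C\alpha^2\omega^2$.

Use the orthonormal basis $e_1,(0,\gamma_y),(0,J\gamma_y)$. In it, the matrix $(u_x,u_y,\nu)$ from (12) is the identity, plus a skew matrix of size $O(\alpha\omega)$, plus $\Psi_x\,e_1\otimes e_1$. Its distance from $SO(3)$ is $O(\alpha^2\omega^2)$.

The metric in the zone is Euclidean up to $O(w^2)$, and $\alpha\omega\le C\Lambda^2w$. So on each triangle, away from the vertices,

$$\operatorname{dist}\big((du,\nu),SO(3)\big)\le C\Lambda^4w^2,\qquad \int|d\nu|^2\le C\sum_{e}\frac{\alpha^2}{\omega}\log\frac1h\le C\Lambda^4\frac{L^3}{w}\log\frac1h .$$

Since $w\asymp(hL)^{1/3}$, the triangle contributes at most

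$$C\Lambda^8\Big(Lw^5+\frac{h^2L^3}{w}\Big)\le C\Lambda^8h^{5/3}L^{8/3}.$$

By property 3 of Proposition 6, the sum is at most $C\Lambda^9h^{5/3}$.

*Step 5: vertices.* Property 2 implies $w_\Delta\ge ch^{1/2}$. So there are $O(1/h)$ vertices, and the discs of radius $2h^2$ around them are disjoint.

On the annulus $h^2<d_g(p,\cdot)<2h^2$ around a vertex $p$, the maps above are defined and Lipschitz. They satisfy $|u-u(p)|\le Ch^2$ and $|du|+|\nu|\le C$. Use a radial cutoff to interpolate $u$ to the constant $u(p)$, and $\nu$ to its mean over the annulus. Extend both as constants inside.

The bound $|du|+|\nu|\le C$ persists, so the first term of the energy increases by $O(h^3)$ in total. By the Poincaré inequality on annuli, $\int|d\nu|^2$ increases by at most a constant factor.

Finally, on each triangle $u$ is within $CL_\Delta$ of its vertex values. Hence $|u-u_0|\le2r_0$ for small $h$. ∎

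## 7. Proofs of the theorems

*Proof of Theorem 1.* Since $\partial S$ is Lipschitz, the flow of a smooth inward transversal field gives diffeomorphisms that map $\bar S$ into $S$ and tend to the identity in $C^1$. Compose $u_0$ with one of them, multiply by a constant slightly below $1$, and mollify. This approximates $u_0$ uniformly by maps that are smooth and strictly short on a compact smooth neighbourhood $M$ of $\bar S$.

By a diagonal argument, it suffices to approximate such a map within $3r_0$, for each fixed $r_0>0$, with energy $o(h^\beta)$.

Choose $\varepsilon\in(0,\frac1{10})$ with $5/3-9\varepsilon>\beta$. Let $u,\nu$ be given by Proposition 8 on a compact neighbourhood $M_0\subset\operatorname{int}M$ of $\bar S$. Let $\Phi(p,z)$ be the normal exponential map of $\Sigma\times\{0\}$ for the metric $G$. Then $\Phi^*G=g+dz^2+O(|z|)$, and the sheet is contained in $\Phi(M_0\times(-Ch,Ch))$.

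Define the Kirchhoff–Love extension

$$y_h(\Phi(p,z))=u(p)+z\,\nu(p).$$

For small $h$ it is within $3r_0$ of the given map, and

$$E_h(y_h)\le C\int_{M_0}\Big(\operatorname{dist}^2\big((du,\nu),SO(3)\big)+h^2|d\nu|^2+h^2\Big)\le Ch^{5/3-9\varepsilon}=o(h^\beta).\qquad∎$$

*Proof of Theorem 2.* Suppose $E_h(y_h)\le Ch^\beta$, and put $\tilde y_h(p,z)=y_h(p,hz)$. Then $d\tilde y_h$ is bounded in $L^2$, and $\|\partial_z\tilde y_h\|_{L^2}\le Ch$. Modulo translations, a subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to a map $u$ independent of $z$.

Let $\|d_p\tilde y_h\|$ be the operator norm of the tangential differential with respect to $g$. Then

$$\int\big(\|d_p\tilde y_h\|-1\big)_+^2\le C\big(E_h(y_h)+h^2\big)\to0 .$$

The integrand is convex, so $u$ is short. This proves compactness and the lower bound. Theorem 1 supplies the recovery sequences. ∎

## References

[Br] U. Brehm, Extensions of distance reducing mappings to piecewise congruent mappings on $\mathbb R^m$, *J. Geom.* 16 (1981).

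[BZ] Yu. D. Burago, V. A. Zalgaller, Isometric piecewise linear immersions of two-dimensional manifolds with polyhedral metrics into $\mathbb R^3$, *St. Petersburg Math. J.* 7 (1996).

[CDS] S. Conti, C. De Lellis, L. Székelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in *Nonlinear Partial Differential Equations*, Abel Symp. 7 (2012).

[CHI] W. Cao, J. Hirsch, D. Inauen, A Nash–Kuiper theorem for isometric immersions beyond Borisov's exponent, preprint (2025).

[CM] S. Conti, F. Maggi, Confining thin elastic sheets and folding paper, *Arch. Ration. Mech. Anal.* 187 (2008), 1–48.

[COT] S. Conti, H. Olbermann, I. Tobasco, Symmetry breaking in indented elastic cones, *Math. Models Methods Appl. Sci.* 27 (2017), 291–321.

[FJMM] G. Friesecke, R. D. James, M. G. Mora, S. Müller, Derivation of nonlinear bending theory for shells from three-dimensional nonlinear elasticity by Gamma-convergence, *C. R. Math.* 336 (2003).

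[JL] S. Jiménez-Bolaños, M. Lewicka, Dimension reduction for thin films prestrained by shallow curvature, arXiv:2010.07672.

[Ku] N. H. Kuiper, On $C^1$-isometric imbeddings I, II, *Indag. Math.* 17 (1955).

[LL] M. Lewicka, H. Li, Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films, arXiv:2607.15838.

[Lo] A. Lobkovsky, S. Gentges, H. Li, D. Morse, T. A. Witten, Scaling properties of stretching ridges in a crumpled elastic sheet, *Science* 270 (1995).

[LP] M. Lewicka, M. R. Pakzad, Scaling laws for non-Euclidean plates and the $W^{2,2}$ isometric immersions of Riemannian metrics, *ESAIM Control Optim. Calc. Var.* 17 (2011).

[LR] H. Le Dret, A. Raoult, The membrane shell model in nonlinear elasticity: a variational asymptotic derivation, *J. Nonlinear Sci.* 6 (1996).

[Na] J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954).

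[Po] A. V. Pogorelov, *Bendings of Surfaces and Stability of Shells*, Amer. Math. Soc., 1988.

[Ve] S. C. Venkataramani, Lower bounds for the energy in a crumpled elastic sheet—a minimal ridge, *Nonlinearity* 17 (2004).

[Vi] G. Vizzari, Energy scaling for von Kármán elastic plates with positional constraints, arXiv:2611.27844.
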